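# Rationally connected varieties over $\mathbb Q_p^{\rm ur}$ and over the Fargues–Fontaine curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth proper rationally connected variety over the maximal unramified extension of a $p$-adic field has a rational point. This is the mixed characteristic Henselian case of the $C_1$-conjecture of Kollár, Lang and Manin. We also prove a Graber–Harris–Starr theorem for the Fargues–Fontaine curve of a $p$-adic field, and Fargues' conjecture that the function field of this curve is $C_1$.

## 1. Introduction

"Rationally connected" (RC) always means geometrically integral and geometrically rationally connected. A field is $C_1$ if every hypersurface of degree $d\le N$ in $\mathbb P^N$ has a rational point.

**Theorem A.** *Let $k$ be the fraction field of a Henselian discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field, for example $k=\mathbb Q_p^{\rm ur}$. Then every smooth proper RC variety over $k$ has a $k$-point.*

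In particular, a smooth proper RC variety over a $p$-adic field has a point over an unramified extension.

The proof uses the Fargues–Fontaine curve. This scheme is not of finite type over a field, but its local structure resembles that of an ordinary curve [FF, Ke]. We show that the resemblance extends to Diophantine questions.

**Theorem B.** *Let $K$ be the function field of the Fargues–Fontaine curve attached to a finite extension $E$ of $\mathbb Q_p$ and a complete algebraically closed nonarchimedean field $F$ of characteristic $p$. Then every smooth proper RC variety over $K$ has a $K$-point, and $K$ is a $C_1$ field.*

### Previous results

The $C_1$-conjecture predicts a rational point on every smooth proper separably rationally connected variety over a $C_1$ field. It is known over finite fields [Es], over function fields of curves over algebraically closed fields [GHS, dJS], and over the equal characteristic analogues of the fields in Theorem A [CT, Théorème 7.5].

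The fields in Theorem A are $C_1$ by Lang [La]. They were the remaining classical case. Apart from surfaces and special families of varieties, the best results over $\mathbb Q_p^{\rm ur}$ were these.

- Duesler and Knecht [DK] obtained a point when $p$ is large in terms of the Hilbert polynomial. Pieropan [Pi] obtained one when $p$ is large in terms of the dimension.
- Esnault, Levine and Wittenberg [ELW] obtained a zero-cycle of $p$-power degree, and one of degree $1$ when $p>\dim+1$.

Kartas [Ka] proved the analogous statement for maximal totally ramified extensions of local fields. Theorem A has no restriction on $p$ or on the dimension.

Fargues [Fa] proved that the curve has trivial Brauer group and conjectured that $K$ is $C_1$. We do not treat arbitrary $C_1$ fields, nor Theorem B for $E$ of characteristic $p$.

### Method

The main technical result, Theorem 4.1, says that the curve over $F'\supset F$ has no global Kähler differentials relative to the curve over $F$. This replaces generic smoothness for spaces of sections, which here are not algebraic varieties. It implies that a one-parameter family of projective equations that is solvable for small parameters is solvable for all parameters (§5).

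We then construct sections of RC fibrations whose degree stays bounded when $E$ is enlarged (§6). For a large unramified extension of $E$, the Newton polygon of such a section has no breaks on a very long interval. This gives approximate points over $E^{\rm ur}$, and Greenberg's theorem gives a point (§8).

Several ideas are borrowed. Deforming and then specializing is the strategy of [GHS, dJS], and §6 adapts the comb smoothing of Kollár, Miyaoka and Mori [Ko]. Section 4 uses the algebraicity argument for positive foliations of Bogomolov–McQuillan and Bost [BM, Bo], and a minimality argument suggested by Kirby's work on exponential fields [Ki]. Lemma 2.3 is a version of Hamilton's implicit function theorem for exact sequences [Ha]. The role of positive slopes is familiar from the Jacobian criterion of [FS]. Howe and Li [HL] apply the Banach implicit function theorem to Banach–Colmez spaces.

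## 2. Preliminaries

### 2.1. The curve

Fix a finite extension $E/\mathbb Q_p$ with uniformizer $\pi$ and residue field $\mathbb F_q$. A *base field* is an algebraically closed field $F\supset\mathbb F_q$, complete for a nontrivial real valuation $v$. Put $|x|=\exp(-v(x))$. Extensions of base fields are isometric. For a tuple $\xi$ in an extension of $F$, let $F(\xi)^{\rm c}$ be the smallest base field inside that extension containing $F$ and $\xi$.

Let $B^b(F)\subset W_{\mathcal O_E}(F)[1/\pi]$ be the ring of series $\sum_{n\gg-\infty}[x_n]\pi^n$ with bounded coefficients. Let $B=B(F)$ be its completion for the valuations
$$v_r\Big(\sum[x_n]\pi^n\Big)=\min_n\,(v(x_n)+nr),\qquad r>0.$$
Let $\varphi$ be the $q$-Frobenius, and put
$$P_m=B^{\varphi=\pi^m},\qquad P=\bigoplus_{m\ge0}P_m,\qquad X_F=\operatorname{Proj}P.$$
We write $P(F)$ when $F$ varies, and $K_F$ for the function field of $X_F$. We use the following results of Fargues and Fontaine [FF, Chapters 1, 4, 6, 8]; see also [FS, II.2], and [Ke, §§2, 4] for (F1).

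**(F1)** For $0\ne f\in B$, the function $r\mapsto v_r(f)$ is finite, concave and piecewise affine with integer slopes. We have $v_{qr}(\varphi f)=qv_r(f)$. Finite sums $\sum[x_n]\pi^n$ approximate $f$, uniformly for $r$ in compact intervals.

**(F2)** We have $P_0=E$. Each $P_m$ is an $E$-Banach space for the multiplicative norm $\|f\|=\exp(-v_1(f))$. The map
$$\Lambda:\mathfrak m_F\to P_1,\qquad \Lambda(\xi)=\sum_{n\in\mathbb Z}[\xi^{q^{-n}}]\pi^n,$$
is a homeomorphism. For $m\geq1$, every element of $P_m$ is a product of $m$ elements of $P_1$.

**(F3)** The scheme $X_F$ is integral, separated, regular, noetherian and one-dimensional. The sheaf $\mathcal O(1)$ is ample, and $H^0(\mathcal O(m))=P_m$. A nonzero $a\in P_1$ has one zero, which is simple. This identifies the closed points with $(P_1\setminus0)/E^\times$. The residue field $C$ at the zero of $a$ is algebraically closed, and
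$$P/aP\cong E\oplus CS\oplus CS^2\oplus\cdots.$$

**(F4)** Give each closed point degree one. Every vector bundle is a direct sum of stable bundles $\mathcal O(\lambda)$ of slope $\lambda\in\mathbb Q$, and slopes add under tensor product. The space $H^0(\mathcal O(\lambda))$ is zero, is $E$, or is infinite-dimensional, according as $\lambda<0$, $\lambda=0$, or $\lambda>0$. For $\lambda\ge0$ we have $H^1(\mathcal O(\lambda))=0$.

Call a bundle *positive* or *negative* if all its slopes are so. A bundle is negative exactly when it has no nonzero section.

An extension $F\subset F'$ gives a flat morphism $X_{F'}\to X_F$, which pulls $\mathcal O(\lambda)$ back to $\mathcal O(\lambda)$. By (F3), a uniformizer at a closed point of $X_F$ remains a uniformizer at the point above it.

A *system over $F$* is a finite list $f=(f_l)$ of homogeneous elements of $P(F)[y_1,\dots,y_n]$, where $y_j$ has a given weight $m_j\ge0$. A *solution over $F'$* is a zero $y\in\bigoplus P_{m_j}(F')$. The Jacobian matrix at $y$ is a bundle map
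$$df_y:\bigoplus\mathcal O(m_j)\to\bigoplus\mathcal O(\deg f_l).$$
On global sections it is the derivative of $f$.

### 2.2. Ultraproducts

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "Almost all" refers to $\mathcal U$. The ultraproduct of a sequence of Banach spaces is the space of bounded sequences, modulo those with $\lim_{\mathcal U}\|x_i\|=0$. It is complete for the norm $\lim_{\mathcal U}\|x_i\|$. Ultraproducts of graded algebras are taken degree by degree.

A star denotes an ultrapower. The ultrapower $F^*$ is a base field containing $F$.

**Lemma 2.1.** *There is an isometric isomorphism $P(F^*)\cong P(F)^*$ of graded $P(F)$-algebras. It takes $\Lambda((\xi_i))$ to $(\Lambda(\xi_i))$ whenever $\sup|\xi_i|<1$.*

*Proof.* Consider the ring of sequences $f_i=\sum_{n\ge n_0}[x_{i,n}]\pi^n$ with $n_0$ independent of $i$ and $\sup_{i,n}|x_{i,n}|<\infty$. By functoriality of Witt vectors, passing to the classes of the coefficient sequences defines a surjective homomorphism to $B^b(F^*)$. The image of $(f_i)$ has norm $\lim_{\mathcal U}\|f_i\|$, because the tails are uniformly small.

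This gives an isometric ring embedding of $B^b(F^*)$ into the ultrapower of the $\|\cdot\|$-completion of $B(F)$. It extends to $B(F^*)$ by continuity. The formula for $\Lambda$ follows from uniform convergence.

Since $v_1(\Lambda(\xi))=\min_n(q^{-n}v(\xi)+n)$, the sequence $\Lambda(\xi_i)$ is bounded exactly when $\sup|\xi_i|<1$. This settles degree one. In higher degrees use (F2). The norm is multiplicative, so after rescaling the factors by powers of $\pi$, a bounded sequence in $P_m$ is a product of $m$ bounded sequences in $P_1$. Finally, $E^*=E$ by local compactness. ∎

The *distance function* of an element $z$ of an extension of $F$ is the function $c\mapsto|z-c|$ on $F$. As $F$ is algebraically closed, it determines the pair $(F(z)^{\rm c},z)$ up to isomorphism over $F$.

**Lemma 2.2.** *For a single element $z$, the field $F(z)^{\rm c}$ embeds in $F^*$ over $F$.*

*Proof.* We may assume $d=\inf_{c\in F}|z-c|>0$. A ball in $F$ of radius greater than $d$ is not covered by finitely many open balls of radius $d$. So we can choose $z_i\in F$ with $|z_i-z|\to d$ and $|z_i-z_j|\ge d$ for $i\ne j$.

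Let $c\in F$. If $|z-c|>d$, then $|z_i-c|=|z-c|$ for large $i$. If $|z-c|=d$, then $d\le|z_i-c|\le|z_i-z|$ for all but at most one $i$. Thus $(z_i)$ and $z$ have the same distance function. ∎

**Lemma 2.3 (Newton's method).** *Let $A_i$ be commutative graded $E$-algebras with Banach graded pieces and submultiplicative norms. Let $A$ be their ultraproduct. Let $f$ be a column of weighted homogeneous polynomials over $A$, and $R$ a matrix of homogeneous relations among them. Suppose that $f,R$ are represented coefficientwise by $f_i,R_i$ over $A_i$, with $R_if_i=0$.*

*Let $y$ be a zero of $f$ in $A$, of the prescribed weights. Suppose that*
$$\ker R(y)=\operatorname{im}(df_y)\quad\text{in }\bigoplus_l A_{\deg f_l}.$$
*Then $y$ has a representative $(y_i)$ with $f_i(y_i)=0$ for almost all $i$.*

*Proof.* Fix $i$. If $f_i(z)\ne0$, say that $z'$ *improves* $z$ when
$$\|f_i(z')\|\le\tfrac12\|f_i(z)\|,\qquad \|z'-z\|\le\|f_i(z)\|^{1/2}.$$
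Start with any representative $(y_i)$, and improve each $y_i$ as long as possible. If the process is infinite, it converges to a zero of $f_i$. The total displacement is at most $\|f_i(y_i)\|^{1/2}$, which tends to zero along $\mathcal U$. So we may assume that each $y_i$ is a zero or cannot be improved.

Suppose $f_i(y_i)\neq0$ for almost all $i$. Write $f_i(y_i)=c_i\beta_i$ with $c_i\in E^\times$ and $|\pi|<\|\beta_i\|\le1$. Then $\lim_{\mathcal U}c_i=0$, and $\beta=(\beta_i)$ is killed by $R(y)$. Hence $\beta=df_y(v)$ for some $v=(v_i)$. Taylor expansion gives $\|f_i(y_i-c_iv_i)\|=o(|c_i|)$ along $\mathcal U$. So $y_i-c_iv_i$ improves $y_i$ for almost all $i$, a contradiction. ∎

## 3. Rigid solutions descend

**Proposition 3.1.** *Let $s\in P_1(F')^n$ solve a system $f$ over $F$. If the kernel $H$ of $df_s$ on $P_1(F')^n$ is finite-dimensional over $E$, then $s\in P_1(F)^n$.*

*Proof.* We first show that the solutions near $s$ form a compact set. By (F4), the kernel bundle of $df_s$ has slopes $\le0$. Its sections are therefore unchanged by the extension $F'\subset(F')^*$.

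Choose a continuous projection $\lambda:P_1(F')^n\to H$. There is a constant $c$ such that
$$\|v\|\le c\max(\|\lambda v\|,\|df_s(v)\|)\quad\text{for all }v.$$
Otherwise Lemma 2.1 would give a nonzero vector over $(F')^*$ killed by both $df_s$ and $\lambda$. This is impossible, since the kernel of $df_s$ is still $H$.

For solutions $s',s''$ tending to $s$, we have $\|df_s(s'-s'')\|=o(\|s'-s''\|)$. Thus $\|s'-s''\|\le c\|\lambda(s'-s'')\|$ for all solutions in a small closed ball around $s$. Since $H$ is locally compact, these solutions form a compact set.

Write $s_j=\Lambda(\xi_j)$ and $F_j=F(\xi_1,\dots,\xi_j)^{\rm c}$. Suppose that $F_n\ne F$. Let $j$ be the largest index with $F_j\ne F_{j-1}$, and put $z=\xi_j$. Let $M$ be the completion of $F_{j-1}(z)$. The separable closure of $M$ is dense in $F_n$.

Every $z'\in F'$ close enough to $z$ has the same distance function on $F_{j-1}$ as $z$. So $z\mapsto z'$ defines an isometric $F_{j-1}$-embedding $\sigma:M\to F'$. These embeddings tend pointwise to the inclusion as $z'\to z$.

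Given $\varepsilon>0$, approximate all the $\xi_l$ within $\varepsilon$ by elements of a finite separable extension $M(\alpha)$. By continuity of roots, we can extend $\sigma$ to $M(\alpha)$ so that $\sigma\alpha\to\alpha$ as $z'\to z$. Extend it further to $F_n$. For all $z'$ in some ball around $z$, we then have
$$\sigma\xi_j=z',\qquad |\sigma\xi_l-\xi_l|\le\varepsilon\quad\text{for all }l.$$
The tuples $(\Lambda(\sigma\xi_l))_l$ solve $f$. For small $\varepsilon$ they lie in the compact set above. Hence a ball of $F'$ lies in a compact set, which is impossible. ∎

## 4. The curve has no relative one-forms

**Theorem 4.1.** *For every extension of base fields $F\subset F'$, the sheaf of Kähler differentials $\Omega=\Omega^1_{X_{F'}/X_F}$ has no nonzero global section.*

Write $X'=X_{F'}$, $K=K_F$ and $K'=K_{F'}$. Let $\mathcal O_x$ be the local ring at a closed point $x\in X'$.

Suppose that $R\subset\mathcal O_x$ is a $\mathbb Q$-subalgebra which is either a field or a discrete valuation ring sharing a uniformizer with $\mathcal O_x$. Then $R\to\mathcal O_x$ is regular, hence a filtered colimit of smooth maps by Néron–Popescu desingularization [St]. Consequently
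$$\Omega_{\mathcal O_x/R}\text{ is torsion-free.}\tag{4.1}$$
In particular, $\Omega$ is torsion-free.

A subsheaf of a torsion-free sheaf is *saturated* if the quotient is torsion-free. Torsion-free quasi-coherent sheaves on $X'$ are flat, so a tensor product of saturated subsheaves is saturated.

Let $K\subset L\subset K'$ with $L/K$ finitely generated. Define:

- $\Omega_L\subset\Omega$, the saturated subsheaf with generic fibre $K'\otimes_L\Omega_{L/K}$;
- $\mathcal N_L\subset\Omega_L$, the saturation of the subsheaf generated by $H^0(\Omega_L)$;
- $\mathcal G_L=\Omega_L/\mathcal N_L$.

The sheaf $\mathcal N_L$ contains a trivial bundle with torsion quotient. Hence $H^1(\mathcal N_L)=0$, and so $H^0(\mathcal G_L)=0$. All coherent subsheaves of $\mathcal G_L$ therefore have degree $\le0$. One of full rank and maximal degree must equal $\mathcal G_L$. Thus $\mathcal G_L$ is a negative vector bundle. Put
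$$\delta(L)=-\deg\mathcal G_L\in\mathbb Z_{\ge0}.$$

**Lemma 4.2.** *If $\delta(L)=0$, then $L=K$.*

*Proof.* Here $\mathcal G_L=0$, so finitely many global forms $\omega_j$ span the generic fibre of $\Omega_L$.

For each closed point $x$, choose a nonzero $t_x\in P_1(F')$ vanishing at $x$. Arrange that $t_\infty\in P_1(F)$ for one point $\infty$. Every $f\in K'^\times$ has the form $c\prod t_x^{n_x}$, with $c\in E^\times$ and $n_x=\operatorname{ord}_x f$.

For a finite set $\Xi\ni\infty$ of closed points, put $K_\Xi=K(t_x/t_\infty:x\in\Xi)$. Let $H_\Xi$ be the space of $v\in P_1(F')^\Xi$ for which $t_x\mapsto v_x$ defines a $P(F)$-derivation
$$P(F)[t_x:x\in\Xi]\to P(F').$$
This is the kernel of the Jacobian of a finite system of relations among the $t_x$: take relations whose gradients span, at the generic point, the gradients of all relations. Each $v\in H_\Xi$ induces a $K$-derivation $D_v:K_\Xi\to K'$. If the divisor of $f$ is supported in $\Xi$, then
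$$D_vf=f\sum_{x\in\Xi}n_x\,v_x/t_x.$$
For such $f$, this formula has two consequences.

(i) $D_vf$ is regular wherever $f$ is.

(ii) If $D_vf=0$ and $n_x\ne0$, then $v_x/t_x$ has no pole, so $v_x\in Et_x$.

Let $\Xi_0$ consist of $\infty$ and the zeros and poles of finitely many nonzero generators of $L/K$. Call $\Xi$ *admissible* if it is obtained from $\Xi_0$ in finitely many steps, each of which adds to the current set $\Xi'$ the zeros and poles of an element of $K_{\Xi'}^\times$. By (ii) and induction on the steps,
$$\dim_E\{v\in H_\Xi:D_v|_L=0\}<\infty\quad\text{for admissible }\Xi.\tag{4.2}$$

The admissible sets form a directed family. Let $\tilde L$ be the union of their fields $K_\Xi$. By construction, $R_x=\tilde L\cap\mathcal O_x$ is either a field or contains a uniformizer of $\mathcal O_x$. The image of $\omega_j$ in $\Omega_{\mathcal O_x/R_x}$ vanishes generically, hence vanishes by (4.1). Thus, on a neighbourhood of $x$,
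$$\omega_j=\sum a_\nu\,df_\nu$$
with $a_\nu,f_\nu$ regular and $f_\nu\in\tilde L^\times$. Finitely many such neighbourhoods cover $X'$. Choose an admissible $\Xi$ containing the zeros and poles of all the $f_\nu$ that occur.

For $v\in H_\Xi$, property (i) gives $\langle\omega_j,D_v\rangle\in H^0(\mathcal O)=E$. If all these pairings vanish, then $D_v|_L=0$. So $H_\Xi$ is finite-dimensional by (4.2). Proposition 3.1 gives $t_x\in P_1(F)$ for all $x\in\Xi$. Hence $L\subset K_\Xi=K$. ∎

*Proof of Theorem 4.1.* Suppose that $H^0(\Omega)\ne0$. Among the finitely generated $L$ with $\mathcal N_L\ne0$, choose one with $\delta(L)$ minimal. By Lemma 4.2, $\delta(L)>0$. Put $\mathcal G=\mathcal G_L$ and $r=\operatorname{rk}\mathcal G\ge1$.

Choose $z_1,\dots,z_r\in L$ whose differentials form a generic basis of $\mathcal G$. Complete them by elements $y_j$ to a transcendence basis of $L/K$. Define derivations $\partial_i:L\to K'$ by
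$$df\equiv\sum_i\partial_i f\,dz_i\pmod{\mathcal N_L}.$$
The forms $\theta_j=dy_j-\sum_i\partial_iy_j\,dz_i$ are a generic basis of $\mathcal N_L$. Let $L_1$ be generated over $L$ by all the $\partial_iy_j$. Then $\partial_iL\subset L_1$.

**Step 1: the map $\mathcal G\to\mathcal G_{L_1}$ is an isomorphism.** Let $\omega=\sum a_j\theta_j\in H^0(\Omega_L)$. As $\omega$ varies, the vectors $(a_j)$ span the whole coordinate space over $K'$. Its exterior derivative is
$$d\omega=\sum_jda_j\wedge\theta_j+\sum_{i,j}a_j\,dz_i\wedge d(\partial_iy_j).\tag{4.3}$$
Regard this as a global section of $\Omega\otimes\Omega$, by antisymmetrization. Its image in $(\Omega/\mathcal N_L)\otimes(\Omega/\Omega_L)$ is
$$\sum_i dz_i\otimes\sum_ja_j\,d(\partial_iy_j).$$
By saturation, this is a global section of $\mathcal G\otimes(\Omega_{L_1}/\Omega_L)$. The forms $d(\partial_iy_j)$ generically span $\Omega_{L_1}/\Omega_L$. So this sheaf is generically generated by images of the positive bundle $\mathcal G^\vee$.

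Let $\mathcal J$ and $\mathcal Q$ be the kernel and cokernel of $\mathcal G\to\mathcal G_{L_1}$. The coherent sheaf $\mathcal Q$ is a quotient of $\Omega_{L_1}/\Omega_L$, so $\deg\mathcal Q>0$ unless $\mathcal Q=0$. Since $\mathcal G$ is negative, $\deg\mathcal J<0$ unless $\mathcal J=0$. We have
$$\delta(L_1)=\delta(L)+\deg\mathcal J-\deg\mathcal Q.$$
As $\mathcal N_{L_1}\ne0$, minimality forces $\mathcal J=\mathcal Q=0$.

In particular, $L_1$ is again minimal. Repeat the construction with the same $z_i$. We obtain fields $L\subset L_1\subset L_2\subset\cdots$, all with $\mathcal G_{L_k}=\mathcal G$. Their union $M$ carries derivations $\partial_i:M\to M$ with $\partial_iz_j=\delta_{ij}$. Moreover,
$$f\in M\cap\mathcal O_x\quad\Longrightarrow\quad\sum_i\partial_if\,dz_i\in\mathcal G_x.\tag{4.4}$$

**Step 2: the $\partial_i$ commute.** The image of (4.3) in $(\Omega/\mathcal N_{L_1})^{\otimes2}$ is
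$$\sum_{i,l,j}a_j(\partial_l\partial_iy_j)\,dz_i\wedge dz_l.$$
By saturation, it is a global section of the negative bundle $\mathcal G^{\otimes2}$, so it is zero. Varying $\omega$ gives $[\partial_l,\partial_i]y_j=0$. Thus the commutators vanish on $L$. The same argument applies to every $L_k$.

Let $M_0\subset M$ be the common kernel of the $\partial_i$. The $z_i$ are algebraically independent over $M_0$.

**Step 3: $M$ is algebraic over $M_0(z_1,\dots,z_r)$.** Suppose that $y\in M$ is transcendental over this field. Let $m_1,\dots,m_N$ be the monomials of degree $\le D$ in $z_1,\dots,z_r,y$, so that $N=\binom{D+r+1}{r+1}$. They are linearly independent over $M_0$. They are sections of $\mathcal O(D\Delta)$, for an effective divisor $\Delta$ independent of $D$.

For $a\in M^N$, put
$$\phi_k(a)=\sum_{i_1,\dots,i_k}\Big(\sum_l a_l\,\partial_{i_1}\cdots\partial_{i_k}m_l\Big)\,dz_{i_1}\otimes\cdots\otimes dz_{i_k}.$$
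Let $V^0=M^N$ and $V^k=\bigcap_{j<k}\ker\phi_j$. By Step 2, $V^k$ has codimension at most $k^r$. For $k\geq 1$ and $a\in V^k$, differentiating the defining equations gives
$$\partial_ia\in V^{k-1},\qquad \phi_k(a)=-\sum_i dz_i\otimes\phi_{k-1}(\partial_ia).\tag{4.5}$$
Hence $\bigcap V^k$ is stable under the $\partial_i$, and its reduced echelon basis has entries in $M_0$. Any vector of this basis would be a linear relation among the $m_l$. So $V^k=0$ for large $k$.

Let $\mathcal V^k\subset\mathcal O^N$ be the saturated subsheaf with generic fibre $K'\otimes_MV^k$. We claim that the $K'$-linear extension of $\phi_k$ is a regular map
$$\mathcal V^k\to\mathcal G^{\otimes k}(D\Delta).$$
This is clear for $k=0$. For the induction step, fix $x$. Since $M\cap\mathcal O_x$ is a discrete valuation ring or a field, the stalk $\mathcal V^k_x$ is generated by vectors $a\in V^k\cap\mathcal O_x^N$. For such $a$, the tensor $\sum dz_i\otimes\partial_ia$ lies in $\mathcal G_x\otimes\mathcal O_x^N$ by (4.4). By (4.5) and saturation, it lies in $\mathcal G_x\otimes\mathcal V_x^{k-1}$. The second formula in (4.5) now proves the claim.

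Thus $\mathcal V^k/\mathcal V^{k+1}$ embeds in $\mathcal G^{\otimes k}(D\Delta)$. Let $n_k$ be its rank, and let $-\mu<0$ be the largest slope of $\mathcal G$. Taking degrees gives
$$0=\deg\mathcal O^N\le ND\deg\Delta-\mu\sum_k kn_k.$$
Put $k_0=\lfloor(N/2)^{1/r}\rfloor$. Then $\sum_{k<k_0}n_k\le k_0^r\le N/2$, so $\sum kn_k\ge k_0N/2$. Therefore $\mu k_0\le2D\deg\Delta$. This is false for large $D$, since $k_0$ grows like $D^{1+1/r}$.

**Step 4: conclusion.** By Step 3, there is a finitely generated extension $L'/K$ inside $M_0$ such that every element of $L$ is algebraic over $L'(z_1,\dots,z_r)$. The compositum $L'L$ is stable under the $\partial_i$, so it equals $M$. Hence $M$ is finitely generated, $M=L_k$ for large $k$, and $M/L'$ has transcendence degree $r$.

The $\partial_i$ kill $L'$, so $\Omega_{L'}\subset\mathcal N_M$. Both are saturated of corank $r$ in $\Omega_M$, so they are equal. Thus $\mathcal N_{L'}=\Omega_{L'}\ne0$ and $\delta(L')=0$. This contradicts Lemma 4.2. ∎

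## 5. Lifting and continuation

**Theorem 5.1.** *Let $F\subset F'$, put $F''=(F')^*$, and consider a system over $F$.*

*(a) Every solution over $F''$ is represented by a sequence, almost all of whose terms are solutions over $F'$.*

*(b) Suppose that the solution is $(u,y)$, where $u\in P_1(F'')\setminus P_1(F)$. Then the sequence $(u_i)$ representing $u$ may be prescribed.*

*Proof.* Write $X=X_F$ and $X''=X_{F''}$. Let $\mathbb V\to X$ be the total space of $\bigoplus\mathcal O(m_j)$, with one summand for each variable. Homogeneous polynomials of degree $d$ are exactly the sections of $\mathcal O(d)$ on $\mathbb V$. The solution is an $X$-morphism $X''\to\mathbb V$. Let $\mathcal Z_0$ be the reduced closure of its image. The given equations vanish on $\mathcal Z_0$.

*A smooth model.* The scheme $X$ is Dedekind of characteristic zero, hence excellent. By resolution of singularities [Te], some blow-up $\mathcal Z\to\mathcal Z_0$ is regular. We may embed it in $\mathcal Z_0\times\mathbb P^N$. By the valuative criterion, the solution lifts to a dominant morphism $s:X''\to\mathcal Z$.

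The flat morphism $\mathcal Z\to X$ is smooth at every point $s(x)$. Over the generic point of $X$, this follows from regularity and characteristic zero. Over a closed point, a uniformizer of $X$ pulls back to a uniformizer at $x$, so it is not in $\mathfrak m_{s(x)}^2$. The fibre is therefore regular at $s(x)$, hence smooth there.

The map $s^*\Omega_{\mathcal Z/X}\to\Omega_{X''/X}$ is injective, since $s$ is dominant and the characteristic is zero. By Theorem 4.1, the bundle $\mathcal T=s^*T_{\mathcal Z/X}$ is positive.

In case (a), put $\mathbb U=X$. In case (b), let $\mathbb U$ be the total space of $\mathcal O(1)$, with coordinate $u$. We claim that
$$\mathcal Z\to\mathbb U\text{ is smooth along }s,\qquad H^1(s^*T_{\mathcal Z/\mathbb U})=0.\tag{5.1}$$
Only (b) needs proof. Take $0\ne t\in P_1(F)$. The function $u/t$ is transcendental over $K_F$. Otherwise its minimal polynomial, with denominators cleared, would contradict Proposition 3.1. So $du:\mathcal T\to\mathcal O(1)$ is nonzero. Its image has positive degree, so $du$ is surjective. This proves smoothness.

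If $\ker(du)$ had a quotient bundle of degree $\le-1$, then $\mathcal T$ would have a nonzero quotient bundle of degree $\le0$. Hence $\ker(du)$ has nonnegative slopes, and (5.1) follows.

*Equations for the model.* The map $X''\to\mathbb P^N$ is given by a tuple $w\in P_m(F'')^{N+1}$ without common zeros. Add these $N+1$ variables of weight $m$, obtaining a total space $\mathbb V'$. Let $\hat{\mathcal Z}\subset\mathbb V'$ be the cone over $\mathcal Z$ in the variables $w$. Away from $w=0$, it is a $\mathbb G_m$-torsor over $\mathcal Z$.

The enlarged solution $\hat s$ lies in the smooth locus of $\hat{\mathcal Z}\to\mathbb U$. Its relative tangent bundle $\hat{\mathcal T}$ is an extension of $s^*T_{\mathcal Z/\mathbb U}$ by $\mathcal O$. So $H^1(\hat{\mathcal T})=0$.

Since $\mathcal O(1)$ is ample on $\mathbb V'$, the ideal sheaf of $\hat{\mathcal Z}$ has a finite presentation by sums of sheaves $\mathcal O(-d)$. Let $f$ be the generators and $R$ the matrix of relations. On $X''$, the kernel of $R(\hat s)$ is the pulled-back normal bundle of $\hat{\mathcal Z}$. The Jacobian of $f$ relative to $\mathbb U$ maps onto this bundle, with kernel $\hat{\mathcal T}$. It is therefore also surjective on global sections.

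Apply Lemma 2.3 with $A_i=P(F')$, using Lemma 2.1. In case (b), first substitute $u_i$ into $f$ and $R$. For almost all $i$ we get morphisms $X_{F'}\to\hat{\mathcal Z}$, whose coordinates represent $\hat s$. Their projections to $\mathcal Z_0$ are the required solutions. ∎

**Corollary 5.2.** *A system over $F$ with a nonzero solution over some extension has a nonzero solution over $F$.*

*Proof.* By (F2), the solution is defined over $F(\xi_1,\dots,\xi_n)^{\rm c}$ for finitely many $\xi_j$. By induction we may take $n=1$. Lemma 2.2 gives a nonzero solution over $F^*$. Apply Theorem 5.1(a) with $F'=F$. ∎

**Theorem 5.3 (continuation).** *Let $f(u,y)$ be a system over $F$, with $u$ of weight one. Suppose that each equation is also homogeneous in $y$ in the ordinary sense. If there is a solution with $y\ne0$ for every $u$ near $0$ in $P_1(F)$, then there is one for every $u\in P_1(F)$.*

*Proof.* For an extension $F'$, let $Y(F')$ be the set of $\xi\in\mathfrak m_{F'}$ for which $f(\Lambda(\xi),y)=0$ has a nonzero solution $y$ over $F'$. These sets have three properties.

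1. Membership of $\xi$ depends only on its distance function on $F$. Indeed, by Corollary 5.2 it can be tested over $F(\xi)^{\rm c}$.
2. If $\xi_i\in Y(F')$ and $\sup|\xi_i|<1$, then $(\xi_i)\in Y((F')^*)$. Indeed, we can rescale the solutions so that $|\pi|<\|y_i\|\le1$.
3. If $\sup|\xi_i|<1$ and $(\xi_i)\in Y((F')^*)\setminus F$, then $\xi_i\in Y(F')$ for almost all $i$. This is Theorem 5.1(b).

Take $F'=F^*$. Lemma 2.2, applied to Gauss norms, gives for each $0<r<1$ an element $z_r\in F'$ with
$$|z_r-c|=\max(r,|c|)\quad\text{for all }c\in F.$$
Put $z_0=0$. For $c\in\mathfrak m_F$, let
$$J(c)=\{r\in[0,1):c+z_r\in Y(F')\}.$$
If $r_i\to r$ in $[0,1)$, then $(c+z_{r_i})\in(F')^*$ has the same distance function on $F$ as $c+z_r$. By properties 1 and 2, $J(c)$ is closed in $[0,1)$. By properties 1 and 3, $J(c)\cap(0,1)$ is open. So if $J(c)$ contains a positive number, it is all of $[0,1)$.

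By the hypothesis and property 2, $J(0)$ contains all small $r$. Thus $J(0)=[0,1)$. For $r>|c|$, the elements $c+z_r$ and $z_r$ have the same distance function. Thus $J(c)=[0,1)$ for every $c$. Taking $r=0$ and using property 1 gives $c\in Y(F)$. ∎

## 6. Sections of bounded degree

**Theorem 6.1.** *Let $W\subset\mathbb P^n_E\times\mathbb P^N_E$ be a smooth integral closed subvariety, with $n\ge1$. Let $\rho:W\to\mathbb P^n$ be the projection. Suppose that $\rho$ is smooth with RC fibres over a dense open set $U$, and that $\rho^{-1}(U)$ has an $E$-point $w_0$.*

*Then there is an integer $e$ with the following property. Form $P$ using any finite extension of $E$ and any base field. For every $m\ge1$ and $b\in P_m^{n+1}$, there is a nonzero $w\in P_{me}^{N+1}$ such that $(b,w)$ satisfies the bihomogeneous equations of $W$.*

*Proof.* **Step 1: a curve over $\bar E$.** We construct $g:\mathbb P^1_{\bar E}\to W_{\bar E}$ such that:

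- $g(0:1)=w_0$, and $\rho g$ is an isomorphism onto a line;
- $\rho$ is smooth along $g$, and $g^*T_\rho$ is globally generated.

Work over $\bar E$. Let $\ell$ be a general line through $o=\rho(w_0)$. The map $\rho$ is transverse to $\ell$. Over $o$ this holds because $\rho$ is smooth there. Elsewhere it follows from generic smoothness of the composite of $\rho$ with projection from $o$. Let $W_\ell$ be the component of the smooth scheme $\rho^{-1}(\ell)$ that dominates $\ell$.

The RC fibration $W_\ell\to\ell$ has a section by [GHS]. By [Ko, IV.6.10], it then has a section through any prescribed points in finitely many distinct smooth RC fibres. So the sections through $w_0$ cover a dense open subset of $W_\ell$.

These sections form countably many algebraic families, and $\bar E$ is uncountable. Hence one family dominates $W_\ell$. By generic smoothness, for a general member $g$ the bundle $g^*T_{W_\ell/\ell}$ is generically generated by global sections. On $\mathbb P^1$, this implies global generation.

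Along $g$, the image of $d\rho$ contains $T_\ell$. By transversality, $\rho$ is smooth along $g$, and $g^*T_\rho=g^*T_{W_\ell/\ell}$.

Put $e=\deg g^*\mathcal O_{\mathbb P^N}(1)$. The same $g$ serves for all finite extensions of $E$. We may therefore assume that $P$ is formed using $E$ itself. Fix $m$, and let $\Sigma\subset P_m^{n+1}$ be the set of $b$ for which the required $w$ exists.

**Step 2: a degeneration of $P$.** Fix $0\ne a\in P_1$. Give a variable $T$ weight one, and give $P[T]$ the Gauss norm. Put
$$A_i=P[T]/(a-\pi^iT),$$
with the quotient norm. The Gauss norm is multiplicative, and $\|a-\pi^iT\|=\|a\|$ for large $i$. So the ideals are closed in each degree, and a bounded sequence of multiples of $a-\pi^iT$ has bounded cofactors. It follows from Lemma 2.1 that the ultraproduct of the $A_i$ is
$$A=P(F^*)[T]/(a).$$
By (F3), there is an algebraically closed field $C\supset E$ such that the degree $d$ part of $A$ is
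$$\{h\in C[S,T]_d:h(0,1)\in E\}.\tag{6.1}$$
For each fixed $i$, on the other hand, $P\to A_i$ is an isomorphism of graded $E$-algebras and a homeomorphism in each degree.

**Step 3: $\Sigma$ has nonempty interior.** Embed $\bar E$ in $C$, and precompose $g$ with $(S:T)\mapsto(S^m:T^m)$. Call the result $g_m$. It is given by tuples of binary forms $b$ and $w$, of degrees $m$ and $me$, each without common zeros. Since $w_0$ is $E$-rational, we may scale the tuples so that their values at $(0,1)$ are $E$-rational. By (6.1), their entries then lie in $A$.

Let $f=(f_l)$ be bihomogeneous generators over $E$ of the ideal of $W$. Let $R$ be a bihomogeneous matrix whose rows generate their relations. Write $d_l$ for the weighted degree of $f_l$. Consider the complex on $\mathbb P^1_C$
$$\mathcal O(me)^{N+1}\xrightarrow{\ \partial f/\partial w\ }\bigoplus_l\mathcal O(d_l)\xrightarrow{\ R\ }\bigoplus_j\mathcal O(d'_j).$$
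It is exact in the middle on every fibre, because $\rho$ is smooth along $g_m$. The kernel $\mathcal T$ of the first map is an extension of $g_m^*T_\rho$ by $\mathcal O$. So $H^1(\mathcal T)=H^1(\mathcal T(-1))=0$.

We check the hypothesis of Lemma 2.3 for the variables $w$. Let $\beta$ be a vector over $A$, of degrees $(d_l)$, killed by $R(b,w)$. Since $H^1(\mathcal T)=0$, there is $v\in C[S,T]_{me}^{N+1}$ with $(\partial f/\partial w)v=\beta$.

At $(0,1)$ this linear equation has coefficients in $E$, so it has an $E$-rational solution $v_0$. Since $H^1(\mathcal T(-1))=0$, we can add a section of $\mathcal T$ to $v$ to arrange $v(0,1)=v_0$. Then $v$ has entries in $A$, as required.

Suppose that $\Sigma$ has empty interior. Using the homeomorphisms of Step 2, we can represent $b$ by tuples $b_i$ over $A_i\cong P$ with $b_i\notin\Sigma$. Apply Lemma 2.3 to $f(b_i,\cdot)$ and $R(b_i,\cdot)$. For almost all $i$, it gives $w_i\ne0$ with $f(b_i,w_i)=0$. This is a contradiction.

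**Step 4: $\Sigma$ is everything.** Let $\Sigma^\circ$ be the interior of $\Sigma$. For $b_0\in\Sigma^\circ$ and $c\in P_{m-1}^{n+1}$, apply Theorem 5.3 to $f(b_0+uc,w)$. It gives $b_0+P_1c\subset\Sigma$. The open set $\Sigma^\circ+P_1c$ therefore lies in $\Sigma^\circ$.

By (F2), the subspaces $P_1c$ generate $P_m^{n+1}$ additively. Hence $\Sigma^\circ=P_m^{n+1}$. ∎

The next lemma supplies the $E$-point needed in Theorem 6.1.

**Lemma 6.2.** *Let $U_0\subset\mathbb A^s_E$ be dense open, with $s\ge0$. Let $\mathcal Z\to U_0$ be smooth and projective with RC fibres. There are $W,\rho,U$ as in Theorem 6.1, and a morphism $U_0\to U$, such that $W\times_{\mathbb P^n}U_0$ is a fibre power $\mathcal Z^d$ over $U_0$, with $d\geq1$.*

*Proof.* Choose $b_0\in U_0(E)$ and a closed point of $\mathcal Z_{b_0}$. Write its residue field as $E[T]/(h_0)$, with $h_0$ monic of degree $d$. Let $V\subset\mathbb A^d$ be the variety of separable monic polynomials of degree $d$. Let $\tilde V\to V$ be the finite étale cover that parametrizes a root.

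Put $U=U_0\times V$, and form the Weil restriction
$$W^\circ=\operatorname{Res}_{(U_0\times\tilde V)/U}(\mathcal Z\times\tilde V).$$
It is smooth and projective over $U$, and its geometric fibres are products of RC varieties. The chosen closed point gives an $E$-point above $(b_0,h_0)$. If $h_1\in V(E)$ splits over $E$, the restriction of $W^\circ$ to $U_0\times\{h_1\}$ is $\mathcal Z^d$.

By resolution of singularities, $W^\circ\to U$ extends to a morphism $W\to\mathbb P^{s+d}$ with $W$ smooth and projective. ∎

## 7. Proof of Theorem B

In characteristic zero, a smooth proper RC variety is the target of a birational morphism from a smooth projective RC variety. So in both main theorems we may assume that the variety is projective.

Let $Z$ be smooth, projective and RC over $K$. It descends to such a variety $Z_0$ over a subfield $L_0\subset K$ finitely generated over $E$. Let $z_1,\dots,z_s$ be a transcendence basis of $L_0/E$. Put $L=E(z_1,\dots,z_s)$ and $Z_1=\operatorname{Res}_{L_0/L}Z_0$. Multiplication $L_0\otimes_LK\to K$ gives a map
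$$Z_1(K)=Z_0(L_0\otimes_LK)\to Z(K).$$
So it suffices to find a $K$-point of $Z_1$.

The variety $Z_1$ is smooth, projective and RC. It spreads out to a family $\mathcal Z\to U_0$ as in Lemma 6.2, because rational connectedness is open in smooth proper families in characteristic zero [Ko, IV.3.11]. Take the resulting $W$.

Every $K$-point of $\mathbb P^n$ has homogeneous coordinates in some $P_m$ with $m\geq 1$. So Theorem 6.1 shows that $W(K)\to\mathbb P^n(K)$ is surjective. Applying this to the image of $(z_1,\dots,z_s)\in U_0(K)$ gives a $K$-point of $Z_1^d$, hence of $Z_1$.

For the $C_1$ property, let $W\to\mathbb P^n$ be the universal hypersurface of degree $d\le N$ in $\mathbb P^N$. Its total space is smooth. Its smooth fibres are points or Fano varieties, hence RC by the theorem of Campana and Kollár–Miyaoka–Mori [Ko, V.2]. The smooth fibre
$$x_0^d=x_1^d+\cdots+x_N^d$$
has an $E$-point. By Theorem 6.1, the fibre over every $K$-point has a $K$-point, whether or not that fibre is smooth. ∎

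## 8. Proof of Theorem A

Fix a base field $F$. Let $E_h/E$ be the unramified extension of degree $h$. Replacing $E$ by $E_h$ leaves $B$ unchanged and replaces $\varphi$ by $\varphi^h$.

**Proposition 8.1.** *Let $Z\subset\mathbb P^N_E$ be defined by finitely many forms $f_l$ over $\mathcal O_E$, and fix $e\ge0$. Suppose that for infinitely many $h$, the $f_l$ have a nonzero common zero*
$$w\in\big(B^{\varphi^h=\pi^e}\big)^{N+1}.$$
*Then $Z(E^{\rm ur})\ne\varnothing$.*

*Proof.* Greenberg's theorem [Gr] says that a finite system of equations over an excellent Henselian discrete valuation ring has a solution if it has one modulo every power of the maximal ideal. Suppose that $Z(E^{\rm ur})=\varnothing$. Applying the theorem on the standard affine charts, we find $M$ such that the $f_l$ have no common zero in $\mathcal O_{E^{\rm ur}}/\pi^M$ with a unit coordinate.

Work in the Witt vectors of the perfect ring $\bar{\mathbb F}_q[X_{j,n}^{1/p^\infty}]$, where $0\le j\le N$ and $0\le n<M$. Expand
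$$f_l\Big(\big(\textstyle\sum_{n<M}[X_{j,n}]\pi^n\big)_j\Big)\equiv\sum_{n<M}[G_{l,n}]\pi^n\pmod{\pi^M}.$$
Every common zero of the $G_{l,n}$ over $\bar{\mathbb F}_q$ has $X_{j,0}=0$ for all $j$. By the Nullstellensatz there are identities
$$X_{j,0}^{\nu}=\sum_{l,\ n<M}H_{j,l,n}G_{l,n}\qquad(0\le j\le N).\tag{8.1}$$
They do not depend on $h$.

Now take $h$ and $w$ as in the statement. Put $Q=q^h$ and $\psi(r)=\min_jv_r(w_j)$. By (F1), $\psi$ is concave and piecewise affine with integer slopes, and
$$\psi(Qr)+eQr=Q\psi(r).$$
Its right derivative therefore drops by exactly $e$ between $r=1$ and $r=Q$. So $\psi$ has at most $e$ breaks in $(1,Q)$. It is thus affine on an interval $[r_1,r_2]$ with
$$r_2/r_1\ge q^{h/(e+1)}.\tag{8.2}$$

Choose finite sums $w'_j=\sum_n[x_{j,n}]\pi^n$ such that $v_r(w_j-w'_j)\ge\psi(r)+r_2$ on this interval. There $\psi$ is the minimum of the finitely many affine functions $v(x_{j,n})+nr$. Being affine, it equals one of them, say the one with index $(j_0,n_0)$.

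Divide $w$ and $w'$ by the unit $[x_{j_0,n_0}]\pi^{n_0}$ of $B$, and rename the coefficients. We still have $f_l(w)=0$. Now $\psi=0$ on $[r_1,r_2]$, and
$$x_{j_0,0}=1,\qquad v(x_{j,n})+nr\ge0\quad\text{for }r\in[r_1,r_2].$$
For $n<0$, the inequality at $r_2$ gives $v(x_{j,n})+nr_1\ge r_2-r_1$. Hence the truncations $z_j=\sum_{n\ge0}[x_{j,n}]\pi^n$ satisfy
$$v_{r_1}(z_j)\ge0,\qquad v_{r_1}(w_j-z_j)\ge r_2-r_1.$$
It follows that $v_{r_1}(f_l(z))\ge r_2-r_1$. Reading off the first $M$ Teichmüller coefficients gives
$$v(G_{l,n}(x))\ge r_2-Mr_1\qquad(n<M).$$

For $0\le n<M$ we also have $v(x_{j,n})\ge-Mr_1$. So $v(H_{j,l,n}(x))\ge-cr_1$, for a constant $c$ that depends only on the identities (8.1). Evaluating (8.1) for $j=j_0$ gives
$$0\ge r_2-(M+c)r_1.$$
For large $h$, this contradicts (8.2). ∎

**The case $k=\mathbb Q_p^{\rm ur}$.** A smooth projective RC variety over $k$ descends to such a variety $Z$ over a finite unramified extension $E$ of $\mathbb Q_p$. Apply Lemma 6.2 with $U_0=\operatorname{Spec}E$. We get $W\to\mathbb P^n$ and a point $[b_1]\in\mathbb P^n(E)$ whose fibre in $\mathbb P^N_E$ is isomorphic to $Z^d$. Let $e$ be the integer of Theorem 6.1.

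For each $h$, apply that theorem over $E_h$, with $m=1$ and $b=ab_1$, where $0\ne a\in B^{\varphi^h=\pi}$. It gives a nonzero $w\in(B^{\varphi^h=\pi^e})^{N+1}$ that satisfies the equations of the fibre. By Proposition 8.1, $Z^d$ has a point over $E^{\rm ur}=k$. So does $Z$.

**The general case.** Let $\kappa$ be the residue field of $k$. By Greenberg's theorem, we may assume that $k$ is complete. It is then finite over $k_0=W(\kappa)[1/p]$. By Weil restriction, we may assume $k=k_0$.

Spread the given variety out to a smooth projective family with RC fibres over an affine scheme $V$ of finite type over $\mathbb Q$. The statement "every rational point of $V$ lifts to a rational point of the family" is a first-order sentence in the language of rings. We have just proved that it holds in $\mathbb Q_p^{\rm ur}$.

By the Ax–Kochen–Ershov theorem in unramified mixed characteristic [vdD], any two Henselian discretely valued fields of characteristic zero, with uniformizer $p$ and algebraically closed residue field, are elementarily equivalent. So the sentence holds in $k_0$. This proves Theorem A. ∎
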